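# The quasineutral limit of the Vlasov–Poisson system for all times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the quasineutral limit of the Vlasov–Poisson system on the torus uniformly on the time interval $[0,\infty)$, with the optimal rate $\varepsilon^2$ in the Debye length. The data are small analytic perturbations of a stable equilibrium, such as a Maxwellian, and their size does not depend on $\varepsilon$. For ions, the result holds for all such data. For electrons, we prove global existence and Landau damping for the limit model, Brenier's kinetic incompressible Euler equation. We then show that each of these solutions is a uniform-in-time limit of Vlasov–Poisson solutions whose data differ from its own by $O(\varepsilon^2)$. Finally, in one dimension, every inhomogeneous limit solution that we construct for ions eventually violates the local Penrose condition at every point.

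## 1. Introduction

Let $d\ge1$ and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, with normalized measure. Consider the Vlasov equation
$$
\partial_tF+v\cdot\nabla_xF-\nabla_x\phi\cdot\nabla_vF=0,\qquad (x,v)\in\mathbb T^d\times\mathbb R^d, \tag{V}
$$
coupled with one of the field equations
$$
-\varepsilon^2\Delta\phi+n(\phi)=\int F\,dv\qquad\text{(ions)}, \tag{I$_\varepsilon$}
$$
$$
-\varepsilon^2\Delta\phi=\int F\,dv-1\qquad\text{(electrons)}. \tag{E$_\varepsilon$}
$$
The function $n$ is real analytic near $0$, with $n(0)=n'(0)=1$. The physical law is $n(\phi)=e^\phi$. In (E$_\varepsilon$) we normalize $\phi$ to have mean zero.

The *quasineutral limit* is the limit $\varepsilon\to0$. For ions, the formal limit is the kinetic isothermal Euler equation if $n=e^\phi$, and the Vlasov–Benney equation if $n=1+\phi$. For electrons, it is the kinetic incompressible Euler equation of Brenier [5], in which $\phi$ is the pressure enforcing $\int F\,dv=1$. These limit equations lose a derivative and are in general ill-posed in Sobolev spaces [1, 18].

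### Previous results

See [21] for a recent survey.

* **Short times.** Grenier [11] justified the electron limit for analytic data. Very small rough perturbations of analytic data were treated by Han-Kwan and Iacobelli [17] and, for ions, by Griffin-Pickering and Iacobelli [13]. Han-Kwan and Rousset [19] treated $n=1+\phi$ for Sobolev data that satisfy a Penrose condition at each $x$.
* **Special limits.** Monokinetic limits hold on compact time intervals on which the limiting fluid solution is smooth [6, 15, 24]. Han-Kwan and Hauray [16] treated limits that are stable homogeneous equilibria.
* **Fixed Debye length.** Nonlinear Landau damping is due to Mouhot and Villani [25]; see also [2, 12, 22] and, for ions, [10]. Final-state problems were solved in [3, 7, 22]. The smallness thresholds in these works depend on $\varepsilon$.
* **Large boxes.** He and Luo [20] obtained uniform damping estimates on large boxes for $n=1+\phi$ and $d\ge3$. In our variables their perturbations have size $O(\varepsilon^d)$ in $L^1_xL^2_v$, so the limit is the equilibrium.
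* **Limit equations.** Local analytic solutions were constructed in [4, 11, 23]. Nguyen [26] proved Landau damping for Vlasov–Riesz systems with analytic data, including Vlasov–Benney.

To my knowledge, the limit has not been justified uniformly in time toward a non-stationary, genuinely kinetic solution. Global existence near a Maxwellian for the kinetic incompressible Euler equation was also open.

### New results

Write $\langle r\rangle=1+|r|$. For $\xi=(k,\eta)\in\mathbb Z^d\times\mathbb R^d$, put $|\xi|=|k|+|\eta|$ and
$$
\hat f(\xi)=\iint e^{-ik\cdot x-i\eta\cdot v}f\,dx\,dv,\qquad
\|f\|_\lambda=\max_{|\alpha|\le d+5}\ \sup_\xi e^{\lambda|\xi|}|\partial_\eta^\alpha\hat f(\xi)|.
$$
Fix an equilibrium $\mu(v)\ge0$ with $\int\mu=1$, $\int v\mu=0$, and $\|\mu\|_{\lambda_*}<\infty$ for some $\lambda_*>0$. For $\omega\in S^{d-1}$, set
$$
K_\omega(u)=u\hat\mu(u\omega),\qquad L_\omega(z)=\int_0^\infty e^{-zu}K_\omega(u)\,du .
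$$
We use the following Penrose conditions, required for all $\omega$ and all $\operatorname{Re}z\ge0$:
$$
\text{(P}_i)\quad L_\omega(z)\notin(-\infty,-1],\qquad\qquad
\text{(P}_e)\quad L_\omega(z)\notin(-\infty,0].
$$

The Maxwellian satisfies both. Indeed, for $\operatorname{Re}z>0$ it gives
$$L(z)=\sqrt{2/\pi}\int_0^\infty \frac{v^2e^{-v^2/2}}{z^2+v^2}\,dv,$$
which is real only for real $z$, and is then positive. On the boundary, $L(0)=1$ and $\operatorname{Im}L(iy)=-\sqrt{\pi/2}\,ye^{-y^2/2}$.

The *profile* of a solution is $g(t,x,v)=F(t,x+tv,v)-\mu(v)$. Let $\phi_k$ be the Fourier coefficients of $\phi$. We prove two kinds of estimates, for all $t\ge0$ and $k\in\mathbb Z^d$. The first is Landau damping toward a scattering state $g_\infty$:
$$
\|g(t)\|_\lambda+e^{\lambda|k|(1+t)}|\phi_k(t)|+e^{\lambda t/4}\|g(t)-g_\infty\|_{\lambda/2}\le C\delta. \tag{1.1}
$$
The second is convergence:
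$$
\|g^\varepsilon(t)-g^0(t)\|_\lambda+e^{\lambda|k|(1+t)}|\phi^\varepsilon_k(t)-\phi^0_k(t)|\le C\delta\varepsilon^2. \tag{1.2}
$$
In particular, (1.2) gives
$$
\sup_{t\ge0}\|\langle v\rangle^{d+5}(F^\varepsilon-F^0)(t)\|_{L^\infty}\le C\delta\varepsilon^2,\qquad
\|\nabla(\phi^\varepsilon-\phi^0)(t)\|_{L^\infty}\le C\delta\varepsilon^2e^{-\lambda t}.
$$

All four theorems have the same quantifiers. There is $\lambda_0>0$ such that, for each $\lambda\in(0,\lambda_0]$, there are $\delta_0,C>0$ **independent of $\varepsilon$** for which the statement holds whenever $f_{\rm in}$ is real and
$$\delta:=\|f_{\rm in}\|_{4\lambda}\le\delta_0.$$

**Theorem 1 (ions).** Assume (P$_i$). For every $\varepsilon\in[0,1]$, the system (V), (I$_\varepsilon$) has a global classical solution with datum $\mu+f_{\rm in}$ that satisfies (1.1). These solutions satisfy (1.2).

**Theorem 2 (kinetic incompressible Euler).** Assume (P$_e$) and the necessary compatibility conditions
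$$\int f_{\rm in}\,dv=0,\qquad \nabla_x\cdot\int vf_{\rm in}\,dv=0.$$
Then (V), (E$_0$) has a global classical solution $(F^0,\phi^0)$ with datum $\mu+f_{\rm in}$ that satisfies (1.1).

**Theorem 3 (electrons).** Let $(F^0,\phi^0)$ be as in Theorem 2. For every $\varepsilon\in(0,1]$, the system (V), (E$_\varepsilon$) has a global classical solution with the same scattering state as $F^0$ that satisfies (1.1) and (1.2). In particular, $\|F^\varepsilon(0)-F^0(0)\|_\lambda\le C\delta\varepsilon^2$. If $F^0(0)\ge0$, then $F^\varepsilon\ge0$.

Each of these solutions is unique in a ball of the spaces of Section 2, and the radius of that ball is independent of $\varepsilon$.

**Theorem 4 (loss of the local Penrose condition).** In Theorem 1, let $d=1$ and $\partial_xf_{\rm in}\not\equiv0$. There is $t_0$ such that, for every $t\ge t_0$ and every $x$, the dispersion function of the profile $F^0(t,x,\cdot)$,
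$$
\mathcal D_{t,x}(z)=n'(\phi^0(t,x))+\int_0^\infty e^{-zu}\,u\,(\mathcal F_vF^0)(t,x,u)\,du ,
$$
has a zero with $\operatorname{Re}z>0$.

Thus Theorem 1 cannot be reached by iterating the local theory of [19]: the limit solution leaves the class where that theory applies and never returns.

**Remarks.**

1. The rate $\varepsilon^2$ is optimal. For ions, $n(\phi^\varepsilon)-n(\phi^0)=\varepsilon^2\Delta\phi^\varepsilon$ at $t=0$. For electrons, $\int(F^\varepsilon-F^0)\,dv=-\varepsilon^2\Delta\phi^\varepsilon$.
2. Theorem 3 concerns prepared data, and I make no claim about arbitrary electron data. Some preparation is necessary for (1.2). If $F^\varepsilon(0)=F^0(0)$, then $\phi^\varepsilon(0)=0$, whereas the initial pressure $\phi^0(0)$ is generally nonzero.
3. In Theorem 1, damping at fixed $\varepsilon>0$ for the two standard laws is known [10, 25], as is damping for $\varepsilon=0$, $n=1+\phi$ [26]. The uniformity in $\varepsilon$, the nonlinear law at $\varepsilon=0$, and the convergence (1.2) are new.

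### Method

We adapt the strategy that Guan and Hu [14] used for the Newtonian limit of viscoelastic flows, which builds on Chemin [8]. A varying radius of analyticity absorbs the lost derivative, uniformly in the singular parameter. Time-integrable decay keeps the total change of radius finite. Extra regularity of the limit solution then gives a convergence rate valid for all time.

Here phase mixing replaces dissipation. Time-dependent radii are also standard in Landau damping [2, 12, 25, 26], and the gain of a derivative by time integration below is related to the averaging estimate in [19].

Electrons present a further obstacle. For a Maxwellian, Langmuir oscillations are damped at a rate that vanishes as $\varepsilon\to0$. We therefore solve the limit equation forward in time, and then solve Vlasov–Poisson backward from the resulting scattering state. The backward linear problem is uniformly solvable at the cost of three time derivatives (Lemma 9). The Poisson and continuity equations allow us to compute these derivatives with no negative power of $\varepsilon$; see (6.2).

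## 2. The bilinear estimate

Implicit constants depend only on $d,\mu,n,\lambda$.

Equation (V) is equivalent to $\partial_tg=Q(\phi,\mu+g)$, where
$$
\widehat{Q(\phi,g)}(t,k,\eta)=-\sum_{\ell\ne0}\phi_\ell(t)\;\ell\cdot(\eta-kt)\;\hat g(t,k-\ell,\eta-\ell t). \tag{2.1}
$$
We treat the initial-value problem (sign $+$) and the final-state problem (sign $-$) together. Put
$$
B^+(\phi,g)(t)=\int_0^tQ(\phi,g)\,ds,\qquad B^-(\phi,g)(t)=-\int_t^\infty Q(\phi,g)\,ds .
$$
Let $I_t$ be $[0,t]$ or $[t,\infty)$, respectively. The equation to solve is
$$
g=g_*+B^\pm(\phi,\mu+g), \tag{2.2}
$$
where $g_*$ is the initial datum or the scattering state.

### Spaces

For $\sigma\in\{d+4,d+6\}$, define
$$
\lambda_\pm(t)=\lambda\big(2\pm\langle t\rangle^{-1/2}\big),\qquad
A_t(\xi)=e^{\lambda_\pm(t)|\xi|}\langle\xi\rangle^\sigma,\qquad a_k(t)=A_t(k,kt),
$$
$$
w_t(k,\eta)=\begin{cases}1,&\eta=kt,\\ \min(\langle t\rangle,\langle\xi\rangle),&\eta\ne kt.\end{cases}
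$$
For both signs, $\lambda_\pm(s)\ge\lambda_\pm(t)$ when $s\in I_t$. Let $X^\pm_\sigma$ and $Y^\pm_\sigma$ be the Banach spaces with norms
$$
\|g\|_X=\max_{|\alpha|\le d+5}\sup_{t\ge0,\,\xi}\frac{A_t(\xi)}{w_t(\xi)}|\partial^\alpha_\eta\hat g(t,\xi)|,\qquad
\|\phi\|_Y=\sup_{t\ge0,\,k}a_k(t)|\phi_k(t)|.
$$
The functions $\partial_\eta^\alpha\hat g$ and $\phi_k$ are required to be continuous. Set $Z^\pm_\sigma=X^\pm_\sigma\times Y^\pm_\sigma$. We omit indices when a statement holds for all choices.

The traces
$$(T^\alpha g)_k(t)=\partial^\alpha_\eta\hat g(t,k,kt)$$
satisfy $\|T^\alpha g\|_Y\le\|g\|_X$. The trace $Tg:=T^0g$ gives the Fourier coefficients of $\int F\,dv-1$.

A time-independent $f$ satisfies $\|f\|_X\lesssim\|f\|_{4\lambda}$. We take $4\lambda_0\le\lambda_*$, so that $\mu\in X$. Also, $Z^+_{d+6}\subset Z^\pm_{d+4}$, and multiplication by $|k|^2$ maps $Y^+_{d+6}$ boundedly into $Y^\pm_{d+4}$.

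If $k=\ell+m$, then $a_k\lesssim a_\ell a_m\min(\langle\ell\rangle,\langle m\rangle)^{-\sigma}$. Since $\sigma-3>d$,
$$
\Big\|\sum_{\ell+m=k}\min(\langle\ell\rangle,\langle m\rangle)^3\,|y_\ell|\,|y'_m|\Big\|_Y\lesssim\|y\|_Y\|y'\|_Y. \tag{2.3}
$$
In particular, $Y$ is an algebra.

**Lemma 5.** For both signs, $\|B^\pm(\phi,g)\|_X\lesssim\|\phi\|_Y\|g\|_X$.

*Proof.* Normalize both norms on the right to be $1$. Fix $t$ and $\xi=(k,\eta)$. For $s\in I_t$ and $\ell\ne0$, put
$$
p=(\ell,\ell s),\qquad q=\xi-p,\qquad r=|\eta-ks|,\qquad E=e^{-(\lambda_\pm(s)-\lambda_\pm(t))|\xi|}\le1 .
$$
We have $|p|=|\ell|\langle s\rangle$ and
$$
\eta-ks=(\eta-\ell s)-(k-\ell)s. \tag{2.4}
$$
Hence $\langle r\rangle\le\langle s\rangle\min(\langle q\rangle,\langle\xi\rangle)$. By the Leibniz rule and $|\xi|\le|p|+|q|$,
$$
A_t(\xi)|\partial_\eta^\alpha\hat B(t,\xi)|\lesssim\sum_{\ell\ne0}\int_{I_t}E\,|\ell|\,\langle r\rangle\,
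\frac{\langle\xi\rangle^\sigma}{\langle p\rangle^\sigma\langle q\rangle^\sigma}\,\min(\langle s\rangle,\langle q\rangle)\,ds. \tag{2.5}
$$
We must bound the right side by $Cw_t(\xi)$.

*The region $|q|\ge|\xi|/2$.* The integrand is at most $C|\ell|^{1-\sigma}\langle s\rangle^{2-\sigma}\langle\xi\rangle E$. We have $\langle s\rangle^{2-\sigma}\lesssim|\lambda_\pm'(s)|$ and
$$\int_{I_t}|\lambda'_\pm(s)|\,\langle\xi\rangle\,E\,ds\le\lambda+1.$$
So this region contributes $O(1)$.

*The region $|q|<|\xi|/2$.* Here $|\xi|/2\le|p|\le3|\xi|/2$, and the integrand is at most $CE\langle r\rangle|\ell|\langle q\rangle^{1-\sigma}$. We claim that
$$
E\langle r\rangle\lesssim w_t(\xi)\langle q\rangle. \tag{2.6}
$$
There are three cases.

(a) Suppose $\langle s\rangle\ge2\langle t\rangle$, which occurs only for the sign $-$. Then $\lambda_-(s)-\lambda_-(t)\gtrsim\langle s\rangle^{-1/2}$ and $|\xi|\ge\frac23\langle s\rangle$. Thus $E\langle s\rangle\lesssim1$, and (2.6) follows from $\langle r\rangle\le\langle s\rangle\langle q\rangle$.

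(b) Suppose $\langle s\rangle<2\langle t\rangle$ and $\eta\ne kt$. Since also $\langle s\rangle\le\frac32|\xi|$, we have $\langle s\rangle\le2w_t(\xi)$. Again (2.6) follows.

(c) Suppose $\langle s\rangle<2\langle t\rangle$ and $\eta=kt$. Then $k\ne0$, $r=|k||t-s|$ and $|\xi|=|k|\langle t\rangle$. The mean value theorem gives
$$E\le\exp\big(-cr\langle t\rangle^{-1/2}\big).$$
If $r\le\langle q\rangle$, there is nothing to prove. Otherwise $\ell\ne k$, because $\ell=k$ gives $r=|q|$. Then (2.4) yields $s\le|k-\ell|s\le r+|q|$. As $t\le s+r$, we obtain $\langle t\rangle\le3r$. Therefore $E\langle r\rangle\le\langle r\rangle e^{-c\sqrt{r/3}}\lesssim1$. This proves (2.6).

The second region therefore contributes at most
$$
Cw_t(\xi)\sum_{\ell\ne0}\int_{\mathbb R}\frac{|\ell|\,ds}{(1+|k-\ell|+|\eta-\ell s|)^{\sigma-2}}
\lesssim w_t(\xi)\sum_\ell\langle k-\ell\rangle^{3-\sigma}\lesssim w_t(\xi).
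$$

Finally, at time $s$ the terms of (2.1) and their $\eta$-derivatives are bounded by $C\langle\xi\rangle|\ell|\langle s\rangle e^{-\lambda|\ell|\langle s\rangle}$. This justifies differentiation under the sum and integral, and gives the required continuity. ∎

### Three elementary facts

**Scattering.** Let $(g,\phi)\in Z$ solve (2.2) and have norm $O(\delta)$, with $\delta\le1$. The first two bounds in (1.1) are immediate. Inserting them in (2.1), and using $\langle\eta-kt\rangle\le\langle t\rangle\langle q\rangle$, gives
$$
\|\partial_tg(t)\|_{\lambda/2}\lesssim\delta\sum_{\ell\ne0}|\ell|\langle t\rangle e^{-\lambda|\ell|\langle t\rangle/2}\lesssim\delta e^{-\lambda t/4}.
$$
So (1.1) holds and $F$ is a classical solution of (V). Similarly, (1.2) follows from an $O(\delta\varepsilon^2)$ bound on the difference in $Z$.

If the solution lies in $Z^+_{d+6}$, letting $t\to\infty$ in the definition of the norm gives
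$$
\|g_\infty\|_{X^-_{d+4}}\le\|g\|_{X^+_{d+6}},\qquad\text{and}\qquad g=g_\infty+B^-(\phi,\mu+g). \tag{2.7}
$$

**Moment identities.** Let $H=g_*+B^\pm(\phi,g)$. The factor $\eta-kt$ in (2.1) vanishes on the trace. Hence, for $|\alpha|\le d+4$,
$$
\partial_t(T^\alpha H)_k=\sum_jk_j(T^{\alpha+e_j}H)_k-\sum_j\alpha_j\sum_{\ell+m=k}\ell_j\phi_\ell\,(T^{\alpha-e_j}g)_m. \tag{2.8}
$$

**Contraction.** Each map $\Gamma:Z\to Z$ used below is defined near $0$ and satisfies, uniformly in $\varepsilon$,
$$
\|\Gamma0\|\lesssim\|g_*\|_X,\qquad\|\Gamma U-\Gamma V\|\lesssim(\|U\|+\|V\|)\|U-V\|. \tag{2.9}
$$
For small $g_*$, it is then a $\frac12$-contraction of a fixed small ball. Its unique fixed point there is $U=\lim_j\Gamma^j0$, and
$$
\|U\|\lesssim\|g_*\|_X,\qquad\|U-V\|\le2\|\Gamma V-V\|\quad\text{for every $V$ in the ball.} \tag{2.10}
$$
All these maps preserve real-valued functions.

## 3. Volterra operators

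For $k\ne0$, write $\omega=k/|k|$ and $D=|k|^{-1}\partial_t$. For a kernel $G$ on $[0,\infty)$, which may depend on $k$, define
$$
(G\star y)_k(t)=\int_{I_t}|k|\,G(|k||t-s|)\,y_k(s)\,ds,\qquad (G\star y)_0=0.
$$
When the integrals converge absolutely, $G_1\star(G_2\star y)=(G_1*G_2)\star y$, where $*$ is convolution on $[0,\infty)$. From (2.1),
$$
TB^\pm(\phi,\mu)=-\mathcal K\phi,\qquad\text{where }\ \mathcal K\phi:=K_{\pm\omega}\star\phi. \tag{3.1}
$$

**Lemma 6.** The operator $G\star$ is bounded on $Y^+$ if $|G(u)|\lesssim e^{-4\lambda u}$. It is bounded on $Y^-$ if $|G(u)|\lesssim e^{\lambda u}$.

*Proof.* Let $u=|k||t-s|$ with $s\in I_t$. The derivative of $\lambda_\pm(t)\langle t\rangle$ lies in $[\frac32\lambda,\frac52\lambda]$. Hence $a_k(t)/a_k(s)$ is at most $e^{5\lambda u/2}\langle u\rangle^\sigma$ for the sign $+$, and at most $e^{-3\lambda u/2}$ for the sign $-$. Integrate in $u$. ∎

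The next lemma is the standard resolvent estimate; compare [12]. A tilde denotes the Laplace transform.

**Lemma 7.** Let $M_b(u)$ depend continuously on a parameter $b$ in a compact set. Suppose that $|M_b|+|M_b'|\lesssim e^{-\theta u}$ for some $\theta>0$, and that $1+\widetilde M_b\ne0$ on $\operatorname{Re}z\ge0$. Then the solution of $G_b+M_b+M_b*G_b=0$ satisfies $|G_b(u)|\lesssim e^{-\theta'u}$ for some $\theta'>0$, uniformly in $b$.

*Proof.* Integration by parts gives $|\widetilde M_b(z)|\lesssim\langle z\rangle^{-1}$ on $\operatorname{Re}z\ge-\theta/2$. By compactness, $|1+\widetilde M_b|\ge c$ on some half-plane $\operatorname{Re}z\ge-\theta'$. Write
$$\widetilde G_b=-\widetilde M_b+\frac{\widetilde M_b^2}{1+\widetilde M_b}.$$
The last term is holomorphic and $O(\langle z\rangle^{-2})$ in that half-plane. Invert it along $\operatorname{Re}z=-\theta'$. ∎

We apply this to two families:

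* Under (P$_i$), take $M=bK_\omega$ with $0\le b\le1$.
* Under (P$_e$), take $M_\omega=(\partial_u+1)^2K_\omega$. Since $K_\omega(0)=0$ and $K_\omega'(0)=1$, we have $1+\widetilde M_\omega=(z+1)^2L_\omega$.

We now fix $\lambda_0$ so that also $4\lambda_0\le\theta'$. Lemmas 6 and 7, with $b=(1+\varepsilon^2|k|^2)^{-1}$ in the first family, give the following.

**Corollary 8.** Under (P$_i$), the operator $P_\varepsilon=1+\varepsilon^2|k|^2+\mathcal K$ has an inverse that is bounded on $Y^\pm$, uniformly in $\varepsilon\in[0,1]$. Under (P$_e$), the operator $I+M_\omega\star$ has a bounded inverse on $Y^+$.

For electrons we need a different estimate.

**Lemma 9.** Assume (P$_e$). For $\kappa>0$, let $R=R_{\kappa,\omega}$ be the continuous solution of
$$\kappa^2R+K_\omega*R=u^2/2.$$
Then $|R(u)|\le Ce^{\lambda u}$, with $C$ independent of $\kappa$ and $\omega$.

*Proof.* We have $K_\omega(0)=0$ and $K_\omega'(0)=1$. Also $K_\omega''(0)=0$, because $\int v\mu=0$. Four integrations by parts give
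$$z^2L_\omega(z)=1+e(z),\qquad|e(z)|\lesssim|z|^{-2}\qquad(\operatorname{Re}z>0).$$
Put $\Pi(z)=1+\kappa^2z^2$. By Gronwall's inequality, $R$ grows at most exponentially. For large $\operatorname{Re}z$,
$$\widetilde R=\frac1{z^3(\kappa^2+L_\omega)}=\frac1{z(\Pi+e)}.$$

We claim that $|\Pi+e|\gtrsim|\Pi|$ on $\operatorname{Re}z\ge\lambda$. On this half-plane,
$$|\Pi|=|z|\,|z^{-1}+\kappa^2z|\ge|z|\operatorname{Re}(z^{-1})\ge\lambda/|z|.$$
So $|e|\le|\Pi|/2$ for $|z|\ge z_0$, with $z_0$ independent of $\kappa$. For $|z|\le z_0$, the values $L_\omega(z)$ lie in a compact set disjoint from $(-\infty,0]$. There,
$$|\Pi+e|=|z|^2|\kappa^2+L_\omega|\gtrsim1+\kappa^2\gtrsim|\Pi|.$$
This proves the claim.

Let $R^0(u)=1-\cos(u/\kappa)$, whose Laplace transform is $1/(z\Pi)$. On $\operatorname{Re}z\ge\lambda$, the difference of the transforms is holomorphic, and
$$
|\widetilde R-\widetilde{R^0}|=\frac{|e|}{|z|\,|\Pi|\,|\Pi+e|}\lesssim\frac1{|z|^3|\Pi|^2}\lesssim|\widetilde{R^0}|^2 .
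$$
We may therefore shift the inversion contour to $\operatorname{Re}z=\lambda$. By Plancherel's theorem,
$$
|R(u)-R^0(u)|\lesssim e^{\lambda u}\int_{\mathbb R}|\widetilde{R^0}(\lambda+iy)|^2dy
=2\pi e^{\lambda u}\int_0^\infty e^{-2\lambda s}R^0(s)^2\,ds\lesssim e^{\lambda u}.
$$
Since $|R^0|\le2$, the lemma follows. ∎

For the sign $-$, define
$$\mathcal R_\varepsilon y=-R_{\varepsilon|k|,-\omega}\star y.$$
By Lemmas 6 and 9, $\mathcal R_\varepsilon$ is bounded on $Y^-$, uniformly in $\varepsilon>0$. It commutes with $\mathcal K$.

Suppose that $y_0=0$ and $D^jy\in Y^-$ for $0\le j\le3$. Three integrations by parts give $-(u^2/2)\star D^3y=y$. Moreover, $(u^2/2)\star$ is injective on nonzero modes, as one sees by differentiating three times. Consequently, for $\psi\in Y^-$ with $\psi_0=0$,
$$
(\varepsilon^2|k|^2+\mathcal K)\psi=y\quad\Longleftrightarrow\quad\psi=\mathcal R_\varepsilon D^3y. \tag{3.2}
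$$

## 4. Ions: proof of Theorem 1

Let $\mathcal N(\phi)=n(\phi)-1-\phi$. For either sign and for small $U=(g,\phi)\in Z$, define
$$
H=g_*+B^\pm(\phi,g),\qquad\psi=P_\varepsilon^{-1}\big(TH-\mathcal N(\phi)\big),\qquad
\Gamma_\varepsilon U=\big(H+B^\pm(\psi,\mu),\,\psi\big). \tag{4.1}
$$
By (3.1), $U$ is a fixed point if and only if (2.2) holds and
$$Tg=(1+\varepsilon^2|k|^2)\phi+\mathcal N(\phi).$$
The latter equation is (I$_\varepsilon$).

Lemma 5, Corollary 8 and the algebra property of $Y$ give (2.9). With the sign $+$ and $g_*=f_{\rm in}$, we obtain solutions $U^\varepsilon$ satisfying
$$\|U^\varepsilon\|_{Z^+_{d+6}}\lesssim\delta\qquad(0\le\varepsilon\le1).$$
This proves (1.1). For small $\delta$, these solutions are also the fixed points in $Z^+_{d+4}$.

Now evaluate (4.1) at $U^0$. Since $TH-\mathcal N(\phi^0)=P_0\phi^0$,
$$
\Gamma_\varepsilon U^0-U^0=\big(B^+(\chi,\mu),\chi\big),\qquad\chi=-\varepsilon^2P_\varepsilon^{-1}\big(|k|^2\phi^0\big).
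$$
Because $\|\phi^0\|_{Y^+_{d+6}}\lesssim\delta$, we have $\|\chi\|_{Y^+_{d+4}}\lesssim\delta\varepsilon^2$. Lemma 5 and (2.10) give $\|U^\varepsilon-U^0\|_{Z^+_{d+4}}\lesssim\delta\varepsilon^2$. This proves (1.2). ∎

## 5. The incompressible equation: proof of Theorem 2

In this section and the next, given $U=(g,\phi)$, we write
$$
H=g_*+B^\pm(\phi,g),\qquad S=TH,\qquad\rho=Tg,\qquad J_m(t)=\nabla_\eta\hat g(t,m,mt).
$$
For $k\ne0$, set $h^{(j)}_k(t)=(\omega\cdot\nabla_\eta)^j\hat H(t,k,kt)$, and set $h_0^{(j)}=0$. Then $\|h^{(j)}\|_Y\lesssim\|H\|_X$ for $j\le3$. By (2.8), for $k\neq0$,
$$
\begin{aligned}
DS_k&=h_k^{(1)},\\
D^2S_k&=h_k^{(2)}-\frac1{|k|}\sum_{\ell+m=k}(\omega\cdot\ell)\,\phi_\ell\,\rho_m,\\
Dh_k^{(2)}&=h_k^{(3)}-\frac2{|k|}\sum_{\ell+m=k}(\omega\cdot\ell)\,\phi_\ell\;\omega\cdot J_m .
\end{aligned} \tag{5.1}
$$
The zero mode is constant: $S_0=\hat g_*(0,0)$.

Take the sign $+$ and $g_*=f_{\rm in}$. On $Z^+_{d+6}$, define
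$$
\psi=(I+M_\omega\star)^{-1}\big(h^{(2)}+2h^{(1)}+h^{(0)}\big),\qquad\Gamma U=\big(H+B^+(\psi,\mu),\,\psi\big).
$$
Lemma 5 and Corollary 8 give (2.9).

We check that $\Gamma$ preserves the closed subspace $\{Tg=0\}$. Suppose $\rho=0$, and let $k\neq0$. By (5.1),
$$(D+1)^2S=h^{(2)}+2h^{(1)}+h^{(0)}.$$
Direct differentiation gives $(D+1)^2\mathcal K\psi=\psi+M_\omega\star\psi$. The new density $\rho^{\rm new}=S-\mathcal K\psi$ therefore satisfies $(D+1)^2\rho^{\rm new}_k=0$. By the compatibility conditions,
$$
\rho_k^{\rm new}(0)=\hat f_{\rm in}(k,0)=0,\qquad D\rho_k^{\rm new}(0)=\omega\cdot\nabla_\eta\hat f_{\rm in}(k,0)=0.
$$
So $\rho_k^{\rm new}=0$. Also $\rho_0^{\rm new}=\hat f_{\rm in}(0,0)=0$.

Thus the fixed point $U^0=(g^0,\phi^0)=\lim_j\Gamma^j0$ solves (2.2) with $Tg^0=0$, and $\|U^0\|_{Z^+_{d+6}}\lesssim\delta$. This proves Theorem 2. ∎

We will need time regularity of the pressure.

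**Lemma 10.** For $0\le j\le3$, $\ \|D^j\phi^0\|_{Y^+_{d+6}}\lesssim\delta$.

*Proof.* Apply (2.8) to $g^0=f_{\rm in}+B^+(\phi^0,\mu+g^0)$, noting that $T(\mu+g^0)_m=\mathbf 1_{m=0}$. The case $\alpha=0$ gives $\sum_ik_i(T^{e_i}g^0)_k=0$. Multiplying the case $\alpha=e_i$ by $k_i$ and summing then gives
$$
|k|^2\phi^0_k=\sum_{i,i'}k_ik_{i'}(T^{e_i+e_{i'}}g^0)_k. \tag{5.2}
$$

We prove by induction on $j\le3$ that
$$
\|\langle k\rangle^{-j}\partial_t^jT^\alpha g^0\|_Y\lesssim\delta\quad(|\alpha|\le5-j),\qquad
\|\langle k\rangle^{-j}\partial_t^j\phi^0\|_Y\lesssim\delta.
$$
The case $j=0$ is known. For $j\ge1$, differentiate (2.8) $j-1$ times. The linear term is controlled by the induction hypothesis. In the convolution, $T^\alpha\mu$ is constant in time, and the factors that arise are at most
$$\max(\langle\ell\rangle,\langle m\rangle)^j\le\langle k\rangle^j\min(\langle\ell\rangle,\langle m\rangle)^j.$$
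So (2.3) gives the first bound. The second follows from (5.2), since $2\le5-j$. ∎

## 6. Electrons: proof of Theorem 3

Throughout this section we use the sign $-$ and the space $Z=Z^-_{d+4}$.

**Proposition 11 (uniform wave operator).** Assume (P$_e$). There is $c>0$, independent of $\varepsilon\in(0,1]$, with the following property. If $g_*$ is time-independent, $\hat g_*(0,0)=0$ and $\|g_*\|_X\le c$, then (V), (E$_\varepsilon$) has a solution $U^\varepsilon$ with scattering state $g_*$ and $\|U^\varepsilon\|_Z\lesssim\|g_*\|_X$. It is unique in a ball of $Z$ independent of $\varepsilon$.

*Proof.* For $\varepsilon\ge0$, let $\mathcal C_\varepsilon\subset Z$ be the closed linear subspace defined by
$$
\phi_0=0,\qquad\rho_m=\varepsilon^2|m|^2\phi_m,\qquad\partial_t\rho_m=m\cdot J_m\qquad(m\in\mathbb Z^d). \tag{6.1}
$$
The last two conditions are the Poisson and continuity equations. On $\mathcal C_\varepsilon$, for $\ell\ne0$,
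$$
\partial_t(\phi_\ell\rho_m)=\phi_\ell\;m\cdot J_m+\frac{|m|^2}{|\ell|^2}\,\phi_m\;\ell\cdot J_\ell. \tag{6.2}
$$
For $\varepsilon>0$ this follows from $\partial_t\phi_\ell=\ell\cdot J_\ell/(\varepsilon^2|\ell|^2)$: the factor $\varepsilon^{-2}$ cancels against $\rho_m$. For $\varepsilon=0$, both sides vanish.

For arbitrary $U\in Z$, define $\Sigma(U)_0=0$ and, for $k\ne0$,
$$
\Sigma(U)_k=h_k^{(3)}-\sum_{\substack{\ell+m=k\\ \ell\ne0}}(\omega\cdot\ell)
\left[\frac{2\phi_\ell\;\omega\cdot J_m}{|k|}+\frac{\phi_\ell\;m\cdot J_m}{|k|^2}+\frac{|m|^2\,\phi_m\;\ell\cdot J_\ell}{|k|^2|\ell|^2}\right].
$$
This expression does not involve $\varepsilon$. By (5.1) and (6.2),
$$
\Sigma(U)=D^3S\qquad\text{whenever $U\in\mathcal C_\varepsilon$ for some $\varepsilon\ge0$.} \tag{6.3}
$$
Termwise differentiation is justified by the exponential decay in $\ell$ and $m$.

The three coefficients in the sum are bounded by
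$$\frac{2|\ell|}{|k|},\qquad\frac{|\ell||m|}{|k|^2},\qquad\frac{|m|^2}{|k|^2}.$$
Each is $O(\min(\langle\ell\rangle,\langle m\rangle)^2)$, because $\max(|\ell|,|m|)\le|k|+\min(|\ell|,|m|)$. By (2.3) and Lemma 5, $\Sigma$ is the sum of a term of size $O(\|g_*\|_X)$ and a bounded quadratic map $Z\to Y$.

Define, on all of $Z$,
$$
\psi=\mathcal R_\varepsilon\Sigma(U),\qquad\Gamma_\varepsilon U=\big(H+B^-(\psi,\mu),\,\psi\big). \tag{6.4}
$$
Since $\mathcal R_\varepsilon$ is uniformly bounded, (2.9) holds uniformly in $\varepsilon$.

We check that $\Gamma_\varepsilon$ preserves $\mathcal C_\varepsilon$. Let $U\in\mathcal C_\varepsilon$. Then $S_0=0$, and $D^jS\in Y$ for $j\le3$ by (5.1), (6.3) and (2.3). By (3.2), the new density is
$$S-\mathcal K\psi=\varepsilon^2|k|^2\psi .$$
This is the Poisson equation. The continuity equation is (2.8) with $\alpha=0$, applied to $H$ and to $B^-(\psi,\mu)$.

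Hence the fixed point $\lim_j\Gamma_\varepsilon^j0$ lies in $\mathcal C_\varepsilon$, and it solves (2.2) and (E$_\varepsilon$). Conversely, any solution in $Z$ lies in $\mathcal C_\varepsilon$, and is a fixed point by (3.2) and (6.3). This gives uniqueness. ∎

*Proof of Theorem 3.* Let $g_\infty$ be the scattering state of $U^0$. It has zero mass, and $\|g_\infty\|_{X^-_{d+4}}\lesssim\delta$ by (2.7). Proposition 11 with $g_*=g_\infty$ gives a solution $U^\varepsilon$ satisfying (1.1).

To compare it with $U^0$, evaluate (6.4) at $U^0\in\mathcal C_0$. By (2.7),
$$g^0=H+B^-(\phi^0,\mu).$$
Taking traces gives $S=\mathcal K\phi^0$, and hence
$$(\varepsilon^2|k|^2+\mathcal K)\phi^0=S+\varepsilon^2|k|^2\phi^0 .$$
By Lemma 10, we may apply (3.2) to this equation. Using (6.3), we obtain
$$\phi^0=\mathcal R_\varepsilon\Sigma(U^0)+\varepsilon^2\mathcal R_\varepsilon\big(|k|^2D^3\phi^0\big).$$
Therefore
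$$
\Gamma_\varepsilon U^0-U^0=\big(B^-(\chi,\mu),\chi\big),\qquad\chi=-\varepsilon^2\mathcal R_\varepsilon\big(|k|^2D^3\phi^0\big).
$$
Lemma 10 gives $\|\chi\|_{Y^-_{d+4}}\lesssim\delta\varepsilon^2$. Lemma 5 and (2.10) then give $\|U^\varepsilon-U^0\|_Z\lesssim\delta\varepsilon^2$, which proves (1.2).

Finally, each $F^\varepsilon$, $\varepsilon\ge0$, is transported by a flow of diffeomorphisms, so its infimum is constant in time. The profiles converge uniformly to $g_\infty$. Thus
$$\inf F^\varepsilon(t)=\inf(\mu+g_\infty)=\inf F^0(0).$$
This proves the assertion on nonnegativity. ∎

## 7. Proof of Theorem 4

Let $(g,\phi)$ be the solution of Theorem 1 with $d=1$ and $\varepsilon=0$.

**Step 1: $g_\infty$ depends on $x$.** Suppose it does not. Let $c=O(\delta)$ solve $n(c)=1+\hat g_\infty(0,0)$. Then $(g_\infty,c)$ is a stationary solution. By (2.7), both this solution and $(g,\phi)$ are fixed points of (4.1) with the sign $-$ and $g_*=g_\infty$. Both have norm $O(\delta)$ in $Z^-_{d+4}$, so they coincide. This contradicts $\partial_xf_{\rm in}\not\equiv0$.

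**Step 2: locating a zero.** Since $g_\infty$ is real, there is a least $m\ge1$ with $\hat g_\infty(-m,\cdot)\not\equiv0$. Choose $y\in\mathbb R$ such that
$$b:=\int_{\mathbb R}e^{-iy\eta}\hat g_\infty(-m,\eta)\,d\eta\ne0.$$
Choose $\theta=\theta(t,x)\in[0,2\pi)$ with $e^{-i(mx+mty+\theta)}=1$. For $\zeta$ in a fixed compact subset of $\mathbb C$, put
$$z=iy+\frac{\log(mt)+i\theta+\zeta}{mt}.$$
For large $t$ we have $0<\operatorname{Re}z<\lambda/4$. Insert the expansion
$$(\mathcal F_vF^0)(t,x,u)=\hat\mu(u)+\sum_ke^{ikx}\hat g(t,k,u+kt)$$
in $\mathcal D_{t,x}(z)$, and use (1.1).

The term $n'(\phi)$, the equilibrium, and the mode $k=0$ together converge to a constant
$$a=1+L_1(iy)+O(\delta).$$
By (P$_i$), $\inf_y|1+L_1(iy)|>0$, so $a\ne0$ when $\delta_0$ is small. The modes $k>0$ contribute $O(e^{-\lambda t})$.

The mode $k=-j<0$ contributes
$$
e^{-ijx-jtz}\int_{-jt}^\infty e^{-z\eta}(\eta+jt)\,\hat g(t,-j,\eta)\,d\eta .
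$$

* For $j<m$, this is $O(te^{-\lambda t/4})$, because $\hat g_\infty(-j,\cdot)=0$.
* For $j>m$, it is $O\big(jte^{-\lambda j}(mte^{\operatorname{Re}\zeta})^{-j/m}\big)$. The sum over these $j$ is $O(t^{-1/m})$.
* For $j=m$, the prefactor equals $e^{-\zeta}/(mt)$. The term tends to $be^{-\zeta}$ by dominated convergence.

Thus $\mathcal D_{t,x}(z)\to a+be^{-\zeta}$ as $t\to\infty$, uniformly in $x$ and locally uniformly in $\zeta$. The limit has a simple zero, since $ab\ne0$. By Rouché's theorem, $\mathcal D_{t,x}$ has a zero with $\operatorname{Re}z>0$ for all large $t$ and all $x$. ∎

## References

[1] A. Baradat, *Nonlinear instability in Vlasov type equations around rough velocity profiles*, arXiv:1811.01350.

[2] J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).

[3] D. Benedetto, E. Caglioti, A. Gagnebin, M. Iacobelli, S. Rossi, *Scattering problem for Vlasov-type equations on the d-dimensional torus with Gevrey data*, arXiv:2405.10182.

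[4] M. Bossy, J. Fontbona, P.-E. Jabin, J.-F. Jabir, *Local existence of analytical solutions to an incompressible Lagrangian stochastic model in a periodic domain*, Comm. PDE 38 (2013).

[5] Y. Brenier, *Une formulation de type Vlasov–Poisson pour les équations d'Euler des fluides parfaits incompressibles*, INRIA report 1070 (1989).

[6] Y. Brenier, *Convergence of the Vlasov–Poisson system to the incompressible Euler equations*, Comm. PDE 25 (2000).

[7] E. Caglioti, C. Maffei, *Time asymptotics for solutions of Vlasov–Poisson equation in a circle*, J. Stat. Phys. 92 (1998).

[8] J.-Y. Chemin, *Le système de Navier–Stokes incompressible soixante dix ans après Jean Leray*, Sémin. Congr. 9, SMF (2004).

[10] A. Gagnebin, M. Iacobelli, *Landau damping on the torus for the Vlasov–Poisson system with massless electrons*, J. Differential Equations 376 (2023).

[11] E. Grenier, *Oscillations in quasineutral plasmas*, Comm. PDE 21 (1996).

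[12] E. Grenier, T. T. Nguyen, I. Rodnianski, *Landau damping for analytic and Gevrey data*, arXiv:2004.05979.

[13] M. Griffin-Pickering, M. Iacobelli, *Singular limits for plasmas with thermalised electrons*, J. Math. Pures Appl. 135 (2020).

[14] R. Guan, Y. Hu, *Global well-posedness and Newtonian limit of the compressible upper-convected Maxwell model in analytic spaces*, arXiv preprint, October 2026.

[15] D. Han-Kwan, *Quasineutral limit of the Vlasov–Poisson system with massless electrons*, arXiv:1004.0932.

[16] D. Han-Kwan, M. Hauray, *Stability issues in the quasineutral limit of the one-dimensional Vlasov–Poisson equation*, Comm. Math. Phys. 334 (2015).

[17] D. Han-Kwan, M. Iacobelli, *Quasineutral limit for Vlasov–Poisson via Wasserstein stability estimates in higher dimension*, arXiv:1503.06097.

[18] D. Han-Kwan, T. T. Nguyen, *Ill-posedness of the hydrostatic Euler and singular Vlasov equations*, Arch. Ration. Mech. Anal. 221 (2016).

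[19] D. Han-Kwan, F. Rousset, *Quasineutral limit for Vlasov–Poisson with Penrose stable data*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[20] L.-B. He, Y. Luo, *Large-box transition in nonlinear Landau damping for the Vlasov–Yukawa equation*, arXiv:2609.15238.

[21] M. Iacobelli, *Quasineutral plasmas and the geometry of kinetic stability*, arXiv:2605.28435.

[22] A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.

[23] P.-E. Jabin, A. Nouri, *Analytic solutions to a strongly nonlinear Vlasov equation*, C. R. Math. 349 (2011).

[24] N. Masmoudi, *From Vlasov–Poisson system to the incompressible Euler system*, Comm. PDE 26 (2001).

[25] C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).

[26] T. T. Nguyen, *Remarks on Landau damping*, arXiv:2505.10058.
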